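\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Af}{{\mathbb A}}
\newcommand{\KK}{{\mathsf K}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fp}{{\mathfrak p}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The character schemes of hyperbolic knots and links}
\author{Claude}
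\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize \noindent\textbf{Abstract.} Let $X_N(M)$ be the scheme of
$\SL_N$-characters of the exterior $M$ of a link in $S^3$. We prove that every
singularity of finite type over $\overline\Q$, nilpotents included, occurs up
to a smooth factor at a Zariski dense character of a hyperbolic link with $c$
components, as soon as $c(N-1)$ is large. Thus Murphy's law holds for the
$\SL_2$-characters of hyperbolic links, and for the characters of hyperbolic
knots when $N$ varies. It fails for each fixed pair $(N,c)$. The link is
constructed from a relation in $K_2$, and superfluous tangent directions are
removed by twisting along unknots. The main step is a Darboux theorem for
$K_2$, which controls the number of symbols in the relation.

\smallskip
\noindent\textbf{AMS Subject Classification.} 14B07, 14M35, 57K10, 57K32,
19C20.}

\section{Introduction}
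The purpose of this paper is to determine which singularities occur on the
character schemes of knots and links. If $M$ is a compact connected manifold,
its character scheme is the affine quotient
$X_N(M)=\Hom(\pi_1M,\SL_N)/\!\!/\SL_N$. Its local ring at an irreducible
representation describes the deformations of that representation. Following
Vakil \cite{V}, one says that a collection of moduli schemes satisfies
\emph{Murphy's law} if every singularity occurs on one of them, up to a smooth
factor. Kapovich and Millson proved this for the schemes $X_2(M)$ of closed
$3$-manifolds \cite{KM}. Their manifolds are built from the orbifolds of
\cite{PP} and are not orientable. To our knowledge the problem has remained
open for orientable $3$-manifolds, and in particular for knots and links.

We solve it over $\overline\Q$. For every scheme $Y$ of finite type and every
closed point $p\in Y$ there is a number $n_0$ such that, whenever
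$c(N-1)\ge n_0$, some hyperbolic link in $S^3$ with $c$ components and exterior
$M$ has a Zariski dense character $\chi$ with
\[ \widehat{\mathcal O}_{X_N(M),\chi}\ \cong\
   \widehat{\mathcal O}_{Y,p}[[t_1,\dots,t_s]] \]
for some $s$ (Theorem~\ref{main}). One may take $N=2$, or one may take $c=1$.
For fixed $N$ and $c$ there are singularities which occur at no irreducible
character (Proposition~\ref{bound}). Hence a set of pairs $(N,c)$ gives all
singularities if and only if it is infinite (Corollary~\ref{iff}).

The proof has three steps. The boundary eigenvalues $\ell_j,m_j$ of a family
of representations satisfy $\sum\{\ell_j,m_j\}=0$ in $K_2\otimes\Q$. We first
show that, up to taking powers, any such relation over a local ring comes from
a hyperbolic link with the smallest possible tangent space
(Theorem~\ref{real}). Secondly, for a cone $Y$ we find a relation which
remembers the equations of $Y$ (Lemma~\ref{class}). This step gives no control
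of the number of symbols, and each superfluous symbol adds a direction in the
character scheme along which the singularity may change. The third step
removes these symbols. It is a Darboux theorem in $K_2$, valid on any
thickening of an isotropic subvariety (Theorem~\ref{darboux}).

The $K_2$-relation goes back to \cite{CCGLS}, see \cite{DGG} for higher rank.
The idea of reversing it by a bordism argument is due to Ghys, cf.
\cite{LiM}. Our passage from a $3$-manifold to a link in $S^3$ is in the
spirit of \cite{GA,JL}, and Lemma~\ref{cocycle} is an infinitesimal form of
the rigidity of elementary groups which Rapinchuk used for a universality
theorem in \cite{Ra}. The second step rests on a theorem of Corti\~nas,
Haesemeyer and Weibel \cite{CHW}. For explicit non-reduced character schemes
of $3$-manifolds see \cite{HP,De}, and for knots with components of large
dimension see \cite{CPY}.

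\subsection{Notations and terminology}
Let $k=\overline\Q$. Schemes and rings are over $k$ unless we say otherwise.
Note that differentials over $k$ and over $\Z$ agree. An \emph{algebraic local
ring} is a ring $A=\mathcal O_{X,q}$, where $q$ is a closed point of a scheme
$X$ of finite type, and $T_A=\Der_k(A,k)$ is its tangent space. If $A$ is
local, $A\langle t\rangle$ denotes the henselization of $A[t_1,\dots,t_s]$ at
the ideal $(\m_A,t)$. We put $\KK(R)=K_2(R)\otimes\Q$, written additively.
This functor commutes with filtered colimits.

Let $T_n=(\mathbb G_m\times\mathbb G_m)^n$, with coordinates $\ell_j,m_j$ and
symplectic form $\omega_n=\sum\dlog\ell_j\wedge\dlog m_j$. We identify its
tangent spaces with $k^{2n}$ by translation. For $\varphi=(\ell_j,m_j)\in
T_n(R)$ and $e\in\Z$ we put
\[ \sigma(\varphi)=\sum_{j=1}^n\{\ell_j,m_j\}\in\KK(R),\qquad
   \varphi^{(e)}=(\ell_j^e,m_j). \]
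Thus $\sigma(\varphi^{(e)})=e\,\sigma(\varphi)$. Finally $\g=\mathfrak{sl}_N(k)$,
with the form $\langle x,y\rangle=\mathrm{tr}(xy)$. A link is
\emph{hyperbolic} if its complement has a complete hyperbolic metric of finite
volume.

\section{Background}
Here we collect the facts on symbols and on representations which are used
later.

\subsection{Symbols}
Let $R$ be a local $k$-algebra. Since its residue field is infinite, $K_2(R)$
is presented by the symbols $\{u,v\}$ of units, subject to bilinearity and
$\{u,1-u\}=0$ (\cite{vdK}). Hence there is a map $\dlog:\KK(R)\to\Omega^2_R$
sending $\{u,v\}$ to $\dlog u\wedge\dlog v$. Moreover, for a proper ideal $J$
the map $\KK(R)\to\KK(R/J)$ is onto, and its kernel is spanned by the symbols
$\{1+a,u\}$ with $a\in J$. We have $\KK(k)=0$, because $K_2$ of a number field
is torsion (\cite{Ga}). The next lemma is standard.

\begin{lemma}\label{sq}
Let $R$ be local and $J^2=0$. There is a homomorphism
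$\Psi:J\otimes_R\Omega^1_R\to\KK(R)$ with $\Psi(a\otimes\dlog u)=\{1+a,u\}$.
Its image is the kernel of $\KK(R)\to\KK(R/J)$, and
$\Psi(p\otimes dq)=-\Psi(q\otimes dp)$ for $p,q\in J$. If
$\varphi=(\ell_j,m_j)$ and $\varphi'=(\ell_j(1+p_j),m_j(1+q_j))$ with
$p_j,q_j\in J$, then
\begin{equation}\label{var}
\sigma(\varphi')-\sigma(\varphi)=\Psi\Big(\sum_j p_j\otimes\dlog m_j
 -q_j\otimes\dlog\ell_j+p_j\otimes dq_j\Big).
\end{equation}
If $R=k\oplus J$, then $\dlog$ induces an isomorphism
$\KK(R)\cong\Omega^2_R\otimes k=\Lambda^2J$.
\end{lemma}

\begin{proof}
We use the Dennis--Stein symbols, which we denote by $(a,b)$ (\cite{W},
III.5.11). They satisfy $(a,b)=\{1-ab,b\}$ if $b$ is a unit, and
\[ (a,b)=-(b,a),\quad (a,b)+(a,b')=(a,b+b'-abb'),\quad
   (a,bb')=(ab,b')+(ab',b). \]
Let $a\in J$. The first and third relations give $2(a,ax)=0$ for all $x\in R$.
It then follows from the first two relations that $(a,b)\in\KK(R)$ is additive
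in $a\in J$ and in $b\in R$. The third is the Leibniz rule, so
$\Psi(a\otimes db)=(-a,b)$ is well defined. Since
$\Psi(p\otimes dq)=\{1+p,1+q\}$, we get the antisymmetry and \eqref{var}. If
$R=k\oplus J$, then $\Psi$ induces a surjection $\Lambda^2J\to\KK(R)$ whose
composition with $\dlog$ is the identity.
\end{proof}

\subsection{Characters and boundary values}
Let $M$ be a compact connected oriented $3$-manifold whose boundary consists
of $c$ tori, and put $n=c(N-1)$. Let $\rho_0:\pi_1M\to\SL_N(k)$ be
irreducible, with character $\chi$. Cohomology is taken with coefficients in
$\g$, twisted by $\rho_0$. Near $\rho_0$ the map
$\Hom(\pi_1M,\SL_N)\to X_N(M)$ is a principal $\mathrm{PGL}_N$-bundle. Thus
$\widehat{\mathcal O}_{X_N(M),\chi}$ carries the universal deformation of
$\rho_0$, and the tangent space at $\chi$ is $H^1(M)$, cf. \cite{LM}. We put
\[ H^1_!(M)=\ker\big(H^1(M)\to H^1(\partial M)\big). \]
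By Poincar\'e duality the image of $H^1(M)$ in $H^1(\partial M)$ is Lagrangian
for the cup product, and $H^1_!(M)$ is dual to the kernel of
$H^2(M)\to H^2(\partial M)$.

Let $\Delta\subset\SL_N$ be the diagonal torus. The formulas
\[ \lambda=(\ell_1\cdots\ell_{N-1})^{-1}\diag(\ell_1^N,\dots,\ell_{N-1}^N,1),
 \quad \mu=\diag\big(m_1,\dots,m_{N-1},(m_1\cdots m_{N-1})^{-1}\big) \]
define an isogeny $T_{N-1}\to\Delta\times\Delta$. So a point
$\varphi\in T_n(R)=T_{N-1}(R)^c$ gives $c$ commuting pairs $(\lambda,\mu)$ in
$\SL_N(R)$.

\begin{definition}
Let $R$ be local. We call $\varphi\in T_n(R)$ {\rm regular} if each of its $c$
matrices $\mu$ has distinct eigenvalues in the residue field. A representation
$\pi_1M\to\SL_N(R)$ has {\rm boundary value} $\varphi$ if, for each $i$, it
sends a chosen positive basis of the fundamental group of the $i$-th boundary
torus to a conjugate of the $i$-th pair $(\lambda,\mu)$.
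\end{definition}

If $\rho_0$ has a regular boundary value, the root spaces of $\g$ contribute
nothing to $H^1(\partial M)$. This group is then the tangent space of $T_n$,
and the image of $H^1(M)$ in it has dimension $n$.

A commuting pair $(\lambda,\mu)$ defines a map from a torus to the classifying
space of the discrete group $\SL_N(R)$, and hence a class $[\lambda,\mu]$ in
$H_2(\SL_N(R),\Q)$. Let $[\varphi]$ be the sum of the $c$ classes given by
$\varphi$.

\begin{lemma}\label{hom}
If $R$ is local, then $[\varphi]=0$ if and only if $\sigma(\varphi)=0$. In
particular $\sigma(\varphi)=0$ for every boundary value $\varphi$.
\end{lemma}

\begin{proof}
The pairing $[\ ,\ ]$ on $\Delta(R)$ is bilinear, alternating and invariant
under the Weyl group. An invariant bilinear form on the cocharacter lattice is
a multiple of the standard one. Hence
$[\lambda,\mu]=\sum_is(\lambda_{ii},\mu_{ii})$, where
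$s(u,v)=\frac12[h(u),h(v)]$ and $h(u)=\diag(u,u^{-1},1,\dots,1)$. This gives
$[\varphi]=N\sum s(\ell_j,m_j)$. Stabilization to $H_2(\SL(R),\Q)=\KK(R)$ sends
$s(u,v)$ to $\{u,v\}$, up to a fixed sign (\cite{Mi}, \S8). So $[\varphi]=0$
implies $\sigma(\varphi)=0$.

For the converse we must show that $s(x,1-x)=0$ when $x$ and $1-x$ are units.
Over the field $\Q(x)$, the lifts of $h(x)$ and $h(1-x)$ to the universal
central extension of $\SL_2$ commute (\cite{St}, \S\S6--7), so the relation
holds there. It therefore holds over $\Q[x,1/f]$ for some polynomial $f\ne0$
divisible by $x(1-x)$. Thus it holds for every $x\in R$ whose residue is not a
root of $f$. For the other $x$ we use the five term identity for
$\partial(x)=x\wedge(1-x)$ in $\Lambda^2(R^\times)\otimes\Q$,
\[ \partial(x)=\partial(y)-\partial\Big(\frac yx\Big)
 +\partial\Big(\frac{1-x^{-1}}{1-y^{-1}}\Big)
 -\partial\Big(\frac{1-x}{1-y}\Big). \]
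For general $y\in\Q$, the residues of the four arguments on the right are not
roots of $f$.
\end{proof}

\section{Links with prescribed boundary values}
In this section we realize a relation in $K_2$ by a link, in such a way that
$H^1_!$ contains no more than it has to. We keep $N\ge2$, $c\ge1$ and
$n=c(N-1)$.

\begin{theorem}\label{real}
Let $A$ be an algebraic local ring and let $\varphi\in T_n(A)$ be regular,
with $\sigma(\varphi)=0$. Then there are an integer $e\ge1$, a hyperbolic link
in $S^3$ with $c$ components and exterior $M$, and a representation
$\rho:\pi_1M\to\SL_N(A)$ with boundary value $\varphi^{(e)}$, such that

{\rm (a)} the image of $\rho$ contains $\SL_N(\Z)$;

{\rm (b)} the tangent map $T_A\to H^1(M)$ of $\rho$ is injective, and its
image contains $H^1_!(M)$.
\end{theorem}

We need two lemmas. Call a subring $A_0\subset A$ \emph{admissible} if
$A_0=\Z[u_1^{\pm1},\dots,u_r^{\pm1}]$ for some units $u_i$ of $A$, if
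$\frac12\in A_0$, and if $T_A\to\Der_\Z(A_0,k)$ is bijective. Every finite
subset of $A$ lies in an admissible subring. Indeed, it lies in a model $A_F$
of $A$ over a number field $F$. Every element of $A_F$ is a sum of two units,
so we can choose $A_0\subset A_F$ so large that $A_F$ is a localization of it.

Let $\Gamma\subset\SL_N(A_0)$ be generated by the elementary matrices
$x_{ij}(a)$, $a\in A_0$. It contains the diagonal matrices of $\SL_N(A_0)$.
These conjugate $x_{ij}(a)$ into $x_{ij}(u^2a)$ for any unit $u$, and $A_0$ is
a finite module over $\Z[u_1^{\pm2},\dots,u_r^{\pm2}]$. Hence $\Gamma$ is
finitely generated.

\begin{lemma}\label{cocycle}
If $A_0$ is admissible, the natural map $\Der_\Z(A_0,k)\to H^1(\Gamma,\g)$ is
bijective.
\end{lemma}

\begin{proof}
It is injective because $x_{12}(a)x_{21}(1)$ has trace $N+a$. For
surjectivity, let $r:\Gamma\to\SL_N(k[\epsilon])$ lift the residual
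representation. We show that a conjugate of $r$ is induced by a ring
homomorphism $A_0\to k[\epsilon]$.

Take $d=\diag(2^{a_1},\dots,2^{a_N})\in\Gamma$, with the differences $a_i-a_j$
for $i\ne j$ pairwise distinct. We may assume that $r(d)$ is diagonal. The
matrix $\log r(x_{ij}(a))$ is additive in $a$, so conjugation by $r(d)$
multiplies it by $2^{a_i-a_j}$. It follows that
$r(x_{ij}(a))=x_{ij}(s_{ij}(a))$ with $s_{ij}$ additive. After a diagonal
conjugation we have $s_{i,i+1}(1)=1$ for all $i$.

Let $j=i+1$, let $u$ be a unit, and put
$w(u)=x_{ij}(u)x_{ji}(-u^{-1})x_{ij}(u)$. The matrix $r(w(u)\,d\,w(u)^{-1})$
commutes with $r(d)$, so it is diagonal. Therefore the $2\times2$ block of
$r(w(u))$ is antidiagonal. This means that $s_{ij}(u)s_{ji}(u^{-1})=1$ and
$r(w(u))=w(s_{ij}(u))$. As $w(u)w(1)^{-1}$ is multiplicative in $u$, so is
$s_{ij}(u)$. The units generate $A_0$ additively, whence $s_{ij}=s_{ji}$ is a
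ring homomorphism. Finally the relation
$[x_{i,i+1}(a),x_{i+1,i+2}(b)]=x_{i,i+2}(ab)$ shows that it does not depend on
$i$.
\end{proof}

Let $M$ be a link exterior and $\rho:\pi_1M\to\Gamma$ a surjection. Let
$O\subset M$ be a knot which is unknotted in $S^3$ and satisfies $\rho(O)=1$.
For $t\in\Z$, surgery on $O$ with coefficient $1/t$ turns $M$ into another
link exterior $M_t$. Since $\rho$ kills the meridian and the longitude of $O$,
it induces a surjection $\pi_1M_t\to\Gamma$ with the same boundary value. A
class $u\in H^1(M)$ has a value $u(O)\in\g$, well defined up to the action of
$\Gamma$.

\begin{lemma}\label{twist}
For all but finitely many $t$ we have $\dim H^1_!(M_t)\le\dim H^1_!(M)$. The
inequality is strict if $\langle u(O),u(O)\rangle\ne0$ for some
$u\in H^1_!(M)$.
\end{lemma}

\begin{proof}
Let $M'$ be the exterior of $O$ in $M$, and let $a,b$ be the meridian and the
longitude of $O$. Let $U$ be the kernel of $H^1(M')\to H^1(\partial M)$. Then
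\[ H^1_!(M_t)=\{u\in U\mid u(a)+t\,u(b)=0\}, \]
and $M_0=M$. The inequality follows from the semi-continuity of the rank of a
matrix. Suppose that equality holds for general $t$. Then the rank is constant
near $t=0$, so each $u\in H^1_!(M)$ extends to $u_t\in U\otimes k[[t]]$ with
$u_t(a)=-t\,u_t(b)$. The cup product of $\partial M'$ vanishes on $H^1(M')$,
and for classes in $U$ only the new torus contributes to it. As $u(a)=0$, we
get
\[ 0=\langle u_t(a),u(b)\rangle-\langle u_t(b),u(a)\rangle
   =-t\,\langle u_t(b),u(b)\rangle. \]
Dividing by $t$ and putting $t=0$ gives $\langle u(O),u(O)\rangle=0$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{real})]
By Lemma~\ref{hom} there is an $e\ge1$ such that the $c$ tori given by
$\varphi^{(e)}$ have total class zero in $H_2(\SL_N(A),\Z)$. This group equals
the second oriented bordism group. So there are a compact oriented $M$, which
we make connected by connected sums, and a representation $\rho$ with boundary
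value $\varphi^{(e)}$. Let $\gamma_i$ be the second basis element of the
$i$-th torus. We may assume that $\mu=\rho(\gamma_1)$ is diagonal.

Elementary matrices generate $\SL_N(A)$. Hence we can choose an admissible
$A_0$ such that $\Gamma$ contains the image of $\rho$, and such that the
elements $\mu_{ii}/\mu_{jj}-1$, $i\ne j$, are units of $A_0$. The relation
$[\mu,x_{ij}(a)]=x_{ij}((\mu_{ii}/\mu_{jj}-1)a)$ shows that $\mu$ normally
generates $\Gamma$. By taking connected sums with copies of $S^1\times S^2$,
we arrange that $\rho$ maps onto $\Gamma$.

Fill $M$ along the curves $\gamma_i$. We get a closed manifold $\widehat M$
containing a link $L$ with exterior $M$. By the Lickorish--Wallace theorem,
surgery on some framed link $L'\subset\widehat M\setminus L$ gives $S^3$. By
an isotopy of $L'$ in $\widehat M$ which pushes a finger through the first
component of $L$, we can multiply the class in $\pi_1M$ of a component of $L'$
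by any conjugate of $\gamma_1^{\pm1}$. After finitely many such moves, $\rho$
kills every component of $L'$, and then it survives the surgery. Thus there
are pairs $(M,\rho)$ in which $M$ is the exterior of a link in $S^3$ with $c$
components, and $\rho$ is a surjection onto $\Gamma$ with boundary value
$\varphi^{(e)}$. Call such a pair \emph{minimal} if $\dim H^1_!(M)$ is as
small as possible.

We claim that every minimal pair satisfies (b). By Lemma~\ref{cocycle} the
tangent map is the inflation map $H^1(\Gamma,\g)\to H^1(M)$. It is injective,
and its image consists of the classes vanishing on $\ker\rho$. Suppose that
$u\in H^1_!(M)$ does not vanish on $\ker\rho$. Then $u(\ker\rho)$ is a
non-zero additive subgroup of $\g$ which is stable under $\SL_N(\Z)$, so it
spans $\g$. Hence $\langle u(\gamma),u(\gamma)\rangle\ne0$ for some
$\gamma\in\ker\rho$. Represent $\gamma$ by a knot $O\subset M$. After changing
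crossings of $O$ with itself, it is unknotted in $S^3$. Now Lemma~\ref{twist}
contradicts minimality, and the claim follows.

It remains to find a hyperbolic minimal pair. By Kawauchi \cite{Ka}, every
link $L_1\subset S^3$ has a hyperbolic \emph{almost identical imitation}. This
is a link $L_1^*$ with a map $(S^3,L_1^*)\to(S^3,L_1)$ which identifies
tubular neighbourhoods, sends exterior to exterior, and becomes homotopic to a
diffeomorphism of pairs when any one component is deleted. Let $L_1$ be the
split union of an unknot and the link $L$ of a minimal pair $(M,\rho)$. We get
a hyperbolic link $O\cup L^*$ with $O$ unknotted and $L^*\cong L$. The induced
map from the exterior of $L^*$ to that of $L$ has degree one. Link groups are
residually finite, hence Hopfian, so this map is bijective on $\pi_1$. Thus
$O$ is null-homotopic in the exterior of $L^*$, which we identify with $M$.
For large $t$ the manifold $M_t$ is hyperbolic by Thurston's Dehn surgery
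theorem, and it gives a minimal pair by Lemma~\ref{twist}.
\end{proof}

The theorem has a purely algebraic consequence, which we use twice in the next
section.

\begin{corollary}\label{ext}
Let $A$ be an algebraic local ring and let $\varphi\in T_n(A)$, where $n\ge1$
is arbitrary. Suppose that $\sigma(\varphi)=0$, that $d\varphi$ is injective
on $T_A$, and that all $m_j^2-1$ are units.

{\rm (a)} The map $\varphi$ factors through a morphism $\iota:V\to T_n$, where
$V$ is a smooth affine variety, $\sigma(\iota)=0$ in $\KK(\mathcal O(V))$, and
the image of $d\iota$ is Lagrangian at every point.

{\rm (b)} The henselization of $\varphi$ factors through a smooth closed
subscheme $C$ of dimension $n$ of the henselization of $T_n$, on which
$\sigma$ vanishes.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{real} with $N=2$ and $c=n$. The image of $T_A$ contains
$H^1_!(M)$ and injects into $H^1(\partial M)$. So $H^1_!(M)=0$, and
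$H^2(M)\to H^2(\partial M)$ is injective. A deformation of $\rho_0$ over an
Artin ring is diagonalizable on each boundary torus, and so it can be lifted
there. Therefore all obstructions in $H^2(\pi_1M,\g)\subset H^2(M)$ vanish,
and $\Hom(\pi_1M,\SL_2)$ is smooth at the residual representation $\rho_0$.

For each boundary torus, adjoin to this scheme an eigenvalue $m_j$ of the
second basis element, and an $e$-th root $\ell_j$ of the corresponding
eigenvalue of the first. We obtain an \'etale neighbourhood $(V,v)$ of
$\rho_0$ and a map $\iota:V\to T_n$ through which $\varphi$ factors. By
Lemma~\ref{hom}, $\sigma(\iota)$ vanishes over $\mathcal O_{V,v}$, hence over
$V$ after shrinking. So $\iota^*\omega_n=0$ and $d\iota$ has rank at most $n$.
Its rank at $v$ is that of $H^1(M)\to H^1(\partial M)$, which is $n$. This
gives (a).

For (b), choose local coordinates $(x,x')$ at $v$ such that $x_1,\dots,x_n$
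are pulled back from $T_n$. Since $d\iota$ has constant rank $n$ and the
characteristic is zero, $\iota$ does not depend on $x'$. We let $C$ be the
image of $\{x'=0\}$.
\end{proof}

\section{A Darboux theorem for $K_2$}
Let $P=k\langle x_1,\dots,x_{2n}\rangle$, with maximal ideal $\m$. Throughout
this section we fix a class $\alpha\in\KK(P)$ such that $\dlog\alpha$ is
non-degenerate, and a point $o\in T_n(k)$ with $m_j(o)^2\ne1$ for all $j$. A
closed subset $Z\subset\Spec P$ is called \emph{isotropic} if $\alpha$
vanishes in $\KK(\kappa(\fp))$ for every $\fp\in Z$. We show that along such a
subset, $\alpha$ is a sum of $n$ symbols to any given order.

\begin{theorem}\label{darboux}
Let $I\subset\m^2$ be an ideal such that $V(I)$ is isotropic. Then there is a
$\varphi\in T_n(P)$ with $\varphi(0)=o$ and $\sigma(\varphi)=\alpha$ in
$\KK(P/I)$.
\end{theorem}

Call an ideal $I\subset\m^2$ \emph{good} if such a $\varphi$ exists. In that
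case $\varphi^*\omega_n$ and $\dlog\alpha$ agree at the origin, so $\varphi$
is \'etale. An ideal lying between a good ideal and $\m^2$ is good. The proof
is an induction on $\dim V(I)$, and it relies on two lemmas. The first is a
version of Moser's argument.

\begin{lemma}\label{moser}
The ideal $\m^2$ is good. If $I$ is good, then so is $I^2$.
\end{lemma}

\begin{proof}
Write the value of $\dlog\alpha$ at the origin as $\sum dp_j\wedge dq_j$, with
linear forms $p_j,q_j$. By the last statement of Lemma~\ref{sq}, the point
$(\ell_j(o)(1+p_j),m_j(o)(1+q_j))$ shows that $\m^2$ is good.

Let $\varphi=(\ell_j,m_j)$ show that $I=(f_1,\dots,f_r)$ is good. We apply
Lemma~\ref{sq} to $I/I^2\subset P/I^2$ and write
$\alpha-\sigma(\varphi)=\Psi(\sum_if_i\otimes\vartheta_i)$ with
$\vartheta_i\in\Omega^1_P$. We look for $\varphi'$ as in \eqref{var}, with
$p_j=\sum_if_ip_{ij}$ and $q_j=\sum_if_iq_{ij}$. It suffices to solve
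\[ \sum_j\Big(p_{ij}\big(\dlog m_j+\sum_lq_{lj}\,df_l\big)
   -q_{ij}\dlog\ell_j\Big)=\vartheta_i,\qquad i=1,\dots,r. \]
These are $2nr$ polynomial equations over $P$ in $2nr$ unknowns. We have
$df_l\in\m\Omega^1_P$, and the forms $\dlog\ell_j,\dlog m_j$ are a basis of
$\Omega^1_P$. Modulo $\m$ the system is therefore linear and invertible, and
it has a solution because $P$ is henselian.
\end{proof}

The units of $P$ have roots of all orders, so $\alpha=\sigma(\psi)$ for some
$b$ and some $\psi\in T_b(P)$. Using $\{u,v\}=\{u,av\}+\{u,a^{-1}\}$ with
$a\in k$ general, we may assume that all the $m_j^2-1$ of $\psi$ are units. As
$\psi^*\omega_b=\dlog\alpha$ is non-degenerate, $\psi$ is an immersion. The
second lemma moves $\psi|_Z$ without changing its symbol. The rescaling of $t$
in the proof is a form of Quillen's dilation argument.

\begin{lemma}\label{move}
Let $Z$ be isotropic of positive dimension, with radical ideal $I_Z$, and let
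$A=P/(I_Z\cap\m^2)$. There is an $H\in T_b(A\langle t_1,\dots,t_s\rangle)$
such that $H|_{t=0}=\psi$, such that $\sigma(H)=\alpha$ in
$\KK(A\langle t\rangle)$, and such that the vectors
$\partial H/\partial t_i|_{t=0}\in A^{2b}$ span a Lagrangian subspace at every
generic point of $Z$.
\end{lemma}

\begin{proof}
Let $S\subset A$ be the complement of the union of the minimal primes. Then
$F=S^{-1}A$ is the product of the residue fields $F_i$ at the generic points
of $Z$. Each $F_i$ is algebraic over the function field of a smooth affine
variety $X_i$, with $\mathcal O(X_i)\subset F_i$, on which $\psi$ is defined
and $\sigma(\psi)=0$. The differentials of the coordinates of $\psi$ generate
$\Omega^1_{F_i}$, so Corollary~\ref{ext}\,(a) applies at a general closed
point of $X_i$. We multiply the resulting varieties by affine spaces to make
their dimensions equal, shrink them, and take their disjoint union. This gives
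a smooth affine $V$ with an \'etale map $\xi:V\to\Af^s$, a map
$\iota:V\to T_b$ with $\sigma(\iota)=0$ and Lagrangian tangent images, and a
point $u\in V(F)$ with $\iota(u)=\psi$.

Let $D$ be the henselization of the ring $A\oplus tF[t]$ along the ideal
$tF[t]$. Since henselization is flat, $D=A\oplus J$ where $J$ is an
$F$-module, and $S^{-1}D=F\oplus J$. The pair $(S^{-1}D,J)$ is henselian, as
this property depends only on the ideal $J$. So $u$ lifts to a point
$\tilde u\in V(S^{-1}D)$ with $\xi(\tilde u)=\xi(u)+t$. Since
$D=A\times_FS^{-1}D$, the points $\psi$ and $\iota(\tilde u)$ define a point
$H\in T_b(D)$.

The map $A\to D$ is flat, and $A/hA=D/hD$ for all $h\in S$. By excision
(\cite{TT}, 2.6.3 and 7.1), $A$ and $D$ have the same $K$-theory with supports
in $V(h)$. As $A\to D$ is split, the localization sequences give
\[ K_2(D)/K_2(A)\ \cong\ K_2(S^{-1}D)/K_2(F). \]
Hence $\KK(D)\to\KK(A)\oplus\KK(S^{-1}D)$ is injective. The class
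$\sigma(H)-\alpha$ is zero in $\KK(A)$, and both of its terms are zero in
$\KK(S^{-1}D)$. So $\sigma(H)=\alpha$ in $\KK(D)$.

Finally $A\oplus tF[t]$ is the filtered colimit, over $h\in S$, of polynomial
rings $A[t']$ with $t'\mapsto t/h$. Thus $H$ and the equation
$\sigma(H)=\alpha$ descend to the henselization along $(t')$ of one of these
rings, which maps to $A\langle t'\rangle$. Over $F$ the derivatives with
respect to $t'$ are $h$ times those with respect to $t$, and they span the
image of $d\iota$ at $u$.
\end{proof}

The plan for the induction step is as follows. The induction hypothesis
provides a smooth subscheme of $T_b$ on which $\sigma$ is a sum of $n$
symbols, and which contains $\psi(Z)$ to high order along a divisor of $Z$. We
then use $H$ to move all of $\psi(Z)$ into it, by an implicit function
argument of the kind due to Tougeron and Elkik, cf. \cite{El}.

\begin{proof}[Proof (of Theorem~\ref{darboux})]
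Let $Z=V(I)$. By Lemma~\ref{moser} it suffices to show that $I_Z\cap\m^2$ is
good, and this is known if $\dim Z=0$. Let $\dim Z>0$, and take $A$ and $H$
from Lemma~\ref{move}.

\emph{Step 1: choice of the divisor.} Give $E=P^{2b}$ the form $\omega_b$, and
let $E_0\subset E$ be the image of $d\psi$. Then $E=E_0\oplus E_0^\perp$, and
$E_0^\perp$ is symplectic of rank $2d$, where $d=b-n$. Let
$\Lambda_i\subset E\otimes F_i$ be the Lagrangian subspaces of
Lemma~\ref{move}. Their intersections with $E_0^\perp\otimes F_i$ are
isotropic. Fix a symplectic basis of $E_0^\perp$, and let
$\Theta\subset E_0^\perp$ be spanned by a general Lagrangian subspace of
$k^{2d}$. Then $\Lambda_i\cap(\Theta\otimes F_i)=0$ for all $i$. Equivalently,
$\Lambda_i$ and $\Theta^\perp=E_0\oplus\Theta$ span $E\otimes F_i$. So the map
\[ v:A^s\longrightarrow(E/\Theta^\perp)\otimes A\cong A^d \]
induced by $\partial H/\partial t|_{t=0}$ is onto at the generic points of
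$Z$. Choose $\delta\in\m_A^2$ in the ideal of $d\times d$ minors of $v$, and
outside all minimal primes. By Cramer's rule there is a matrix $Q$ with
$vQ=\delta\cdot1$. Let $\fa\subset\m^2$ be the inverse image of $\delta^3A$ in
$P$. Then $V(\fa)$ is isotropic and of smaller dimension than $Z$. By
induction $\fa^2$ is good, say by means of $\varphi$.

\emph{Step 2: the smooth subscheme.} Let $\theta_i=(\theta'_{ij},\theta''_{ij})_j$,
$1\le i\le d$, be a basis of $\Theta$. Put
$B=P[\epsilon_1,\dots,\epsilon_d]/(\fa^2,\epsilon_i\epsilon_l)$ and
\[ \psi_B=\psi\cdot\Big(1+\sum_i\epsilon_i\theta_i\Big)\in T_b(B). \]
We compute $\sigma(\psi_B)-\sigma(\psi)$ by \eqref{var}. The terms which are
linear in $p,q$ add up to $\sum_i\epsilon_i\otimes\omega_b(\theta_i,d\psi)$,
and this is zero since $\Theta\perp E_0$. The other terms give
$\sum_{i,l}\Psi(a_{il}\epsilon_i\otimes d\epsilon_l)$, where
$a_{il}=\sum_j\theta'_{ij}\theta''_{lj}$. The matrix $(a_{il})$ is symmetric
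since $\Theta$ is isotropic, so this sum vanishes by the antisymmetry of
$\Psi$. Hence $\sigma(\psi_B)=\alpha=\sigma(\varphi)$ in $\KK(B)$.

The point $(\psi_B,\varphi^{(-1)})\in T_{b+n}(B)$ therefore has $\sigma=0$. It
descends, together with this relation, to an algebraic local ring with
henselization $B$. The tangent space of $B$ has dimension $2n+d=b+n$, and
$d\psi_B$ is injective on it. By Corollary~\ref{ext}\,(b), $\Spec B$ lies in a
smooth germ $C\subset T_{b+n}$ of dimension $b+n$ on which $\sigma=0$. As $C$
and $B$ have the same tangent space, the first projection embeds $C$ in the
henselization of $T_b$ at $\psi(0)$. There it is defined by $d$ equations
$f=(f_1,\dots,f_d)$ with independent differentials. Inverting the
$\ell$-coordinates of the second projection, we get a map $\pi:C\to T_n$ with
$\pi(\psi(0))=o$ and
\begin{equation}\label{red}
\sigma(\pi)=\sigma(C\hookrightarrow T_b)\quad\text{in }\KK(\mathcal O(C)).
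\end{equation}

\emph{Step 3: moving $Z$ into $C$.} The equation $f(\psi_B)=0$ says that
$f(\psi)$ and $df(\Theta)$ have entries in $\fa^2$. Differentiating, we see
that $df(E_0)$ has entries in $\fa$. Thus, modulo $\fa$, the surjection
$df:E\to P^d$ induces an isomorphism on $E/\Theta^\perp$. Let $G(t)=f(H(t))$,
and let $G'$ be its Jacobian matrix at $t=0$. Then $G(0)\in\delta^6A^d$, and
$G'\equiv Uv$ modulo $\delta^3$ for an invertible matrix $U$. So $G'Q$ is
$\delta$ times an invertible matrix, and after changing $Q$ we have
$G'Q=\delta\cdot1$. Substituting $t=\delta Q\tau$ we obtain
\[ G(\delta Q\tau)=\delta^2\big(a+\tau+R(\tau)\big),\qquad
   a\in\m_AA^d,\quad R\in(\tau)^2A\langle\tau\rangle^d. \]
Since $A$ is henselian, the expression in parentheses has a zero $\tau$ with
entries in $\m_A$. The point $\psi'=H(\delta Q\tau)\in T_b(A)$ then lies in
$C$. By \eqref{red} and Lemma~\ref{move},
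\[ \sigma(\pi(\psi'))=\sigma(\psi')=\alpha\quad\text{in }\KK(A). \]
Any lift of $\pi(\psi')$ to $T_n(P)$ shows that $I_Z\cap\m^2$ is good.
\end{proof}

\section{The singularities of character schemes of links}
We can now prove the main result of the paper.

\begin{theorem}\label{main}
Let $Y$ be a scheme of finite type over $\overline\Q$ and let $p\in Y$ be a
closed point. There is an $n_0$ with the following property. For all $N\ge2$
and $c\ge1$ with $c(N-1)\ge n_0$, there are a hyperbolic link in $S^3$ with
$c$ components and exterior $M$, and a Zariski dense representation
$\pi_1M\to\SL_N(\overline\Q)$ with character $\chi$, such that $(X_N(M),\chi)$
and $(Y\times\Af^s,(p,0))$ have a common \'etale neighbourhood for some $s$.
\end{theorem}

We shall deduce it from a more precise statement about cones.

\begin{proposition}\label{cone}
Let $Y\subset\Af^n$ be the scheme defined by quadratic forms $g_1,\dots,g_r$
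in $y_1,\dots,y_n$, and let $W=Y\times\Af^r$. Suppose $n=c(N-1)$. Then there
are a hyperbolic link with $c$ components and exterior $M$, an \'etale
neighbourhood $W'$ of $0\in W$, and an \'etale morphism $W'\to X_N(M)$ whose
image consists of characters of Zariski dense representations.
\end{proposition}

Let $z_1,\dots,z_r$ be the coordinates of $\Af^r$. We use the conormal map
\[ \beta:\Af^{n+r}\to\Af^{2n},\qquad (y,z)\mapsto(y,\eta),\qquad
   \eta_j=\sum_iz_i\,\partial g_i/\partial y_j. \]
It pulls the form $\vartheta=\sum\eta_j\,dy_j$ back to $\sum z_i\,dg_i$, which
is zero in $\Omega^1_W$. The next lemma turns this identity into an identity
in $K_2$. Let $P=k\langle y,\eta\rangle$.

\begin{lemma}\label{class}
There are a class $\alpha\in\KK(P)$ and an ideal $I\subset\m^2$ such that

{\rm (a)} at the origin, $\dlog\alpha$ is a non-zero multiple of $d\vartheta$;

{\rm (b)} $V(I)$ is isotropic for $\alpha$;

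{\rm (c)} the map $\beta^*:P\to\mathcal O^h_{W,0}$ kills $I$ and $\alpha$.
\end{lemma}

\begin{proof}
For a $k$-algebra $R$ essentially of finite type, let $\Omega^t_R$ be the
kernel of $\Omega^1_R\to H^0_{cdh}(\Spec R,\Omega^1)$. It is zero if $R$ is a
field. It contains every form which vanishes at all residue fields of $R$.
Indeed, such a form pulls back to zero on any smooth scheme, and $\Spec R$ has
a $cdh$-cover by smooth schemes.

Write $\mathcal F_E$ for the homotopy fibre of the map from a theory $E$ to
its $cdh$-hypercohomology. By \cite{CHW}, Thm.\;1.6, there is a natural
isomorphism $\pi_1\mathcal F_{HC}\cong\pi_2\mathcal F_K$, where $HC$ is cyclic
homology over $\Q$. By \cite{CHW}, Thm.\;2.2, the weight one part of
Hochschild homology has $\pi_1\mathcal F_{HH^{(1)}}(R)=\Omega^t_R$. So we have
a natural homomorphism
\[ \tau_R:\ \Omega^t_R\longrightarrow\pi_1\mathcal F_{HC}(R)\cong
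   \pi_2\mathcal F_K(R)\longrightarrow\KK(R). \]
If $R=k\oplus J$ with $J^2=0$, the fibres are the theories relative to $J$.
Then $\tau_R$ induces a bijection from $HC_1(R,J)=\Omega^1_R/dR=\Lambda^2J$
onto $\KK(R)$, which is $\Lambda^2J$ by Lemma~\ref{sq}. This additive
bijection commutes with $\mathrm{GL}(J)$. Looking at homotheties we see that
it is $k$-linear, so it is a non-zero scalar by Schur's lemma.

Let $\mathfrak b$ be the kernel of $\beta^*:k[y,\eta]\to\mathcal O(W)$, and
put $B=k[y,\eta]/(\mathfrak b\cap(y,\eta)^2)$. Every minimal prime of $B$ is
contracted from $\mathcal O(W)$. In characteristic zero, field extensions are
injective on differentials. So $\vartheta$ vanishes at the generic points of
$\Spec B$, and hence on a resolution of singularities of
$(\Spec B)_{red}$. As the resolution is surjective, $\vartheta$ vanishes at
all residue fields of $B$. Thus $\vartheta\in\Omega^t_B$.

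Let $P/I$ be the henselization of $B$ at the origin, and let
$\alpha\in\KK(P)$ lift the image of $\tau_B(\vartheta)$. Now (a), (b) and (c)
follow from the naturality of $\tau$ for the maps from $B$ to $P/\m^2$, to its
residue fields, and to $\mathcal O(W)$ respectively.
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{cone})]
Let $o\in T_n(k)$ have distinct prime numbers as its coordinates $m_j$. Apply
Theorem~\ref{darboux} to $\alpha$ and $I$. We get an \'etale
$\varphi\in T_n(P)$ such that $\varphi\beta\in T_n(\mathcal O^h_{W,0})$ is
regular and $\sigma(\varphi\beta)=0$. The point and the relation descend to
the local ring $A$ of an \'etale neighbourhood $W'$ of $0$. Let $e$, $M$ and
$\rho$ be given by Theorem~\ref{real}, and let $\chi$ be the residual
character.

The differential of $\varphi\beta$ at $0$ has rank $n$, because the $\eta_j$
pull back to quadrics. So $T_A$ and $H^1(M)$ have the same image in
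$H^1(\partial M)$, and Theorem~\ref{real}\,(b) shows that $T_A\to H^1(M)$ is
bijective. We may therefore write the map of complete local rings given by
$\rho$ as
\[ R:=\widehat{\mathcal O}_{X_N(M),\chi}=k[[y,z]]/J'\longrightarrow
   \widehat A=k[[y,z]]/J,\qquad J'\subset J=(g_1,\dots,g_r). \]
We claim that $J'=J$.

By Hensel's lemma, the universal deformation over $R$ has a boundary value
$\varphi_R$ which lifts $(\varphi\beta)^{(e)}$. By Lemma~\ref{hom},
$\varphi_R^*\omega_n=0$. Lift $\varphi_R$ to $\tilde\varphi\in T_n(k[[y,z]])$
and put $\tilde\omega=\tilde\varphi^*\omega_n$. In terms of continuous
differentials we then have
\begin{equation}\label{iso}
\tilde\omega\ \in\ J'\,\Omega^2+dJ'\wedge\Omega^1.
\end{equation}
Give the variables $y,z$ and their differentials degree one. We compute the
part $\tilde\omega_3$ of degree three in two ways.

Regard $\varphi\beta$ as a point of $T_n(k[[y,z]])$. At the origin
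$\varphi^*\omega_n$ is a non-zero multiple of $d\vartheta$, and
$\beta^*d\vartheta=\sum dz_i\wedge dg_i$. The higher terms of
$\varphi^*\omega_n$ contribute in degree three only if they involve neither
$\eta$ nor $d\eta$. The logarithms of the coordinates of $\tilde\varphi$ and
of $(\varphi\beta)^{(e)}$ differ by elements of $J$. The quadratic parts of
these elements involve only $y$, and so do the linear parts of the logarithms.
Hence
\[ \tilde\omega_3=a\sum_idz_i\wedge dg_i+(\text{a form in $y$ and $dy$}),
   \qquad a\in k^\times. \]
On the other hand, let $J'_2$ be the space of quadratic parts of elements of
$J'$. It lies in the span of the $g_i$. By \eqref{iso},
\[ \tilde\omega_3=\sum_idz_i\wedge dq_i+\sum_jdy_j\wedge dq'_j,
   \qquad q_i,q'_j\in J'_2. \]
Comparing the two expressions, we find $ag_i=q_i\in J'_2$. So
$J=J'+(y,z)J$, and the claim follows from Nakayama's lemma.

After shrinking $W'$, the representation $\rho$ is defined over $W'$, its
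image still contains $\SL_N(\Z)$, and by the claim the induced map
$W'\to X_N(M)$ is \'etale.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{main})]
The statement is local at $p$, so we may assume that $Y$ is projective. After
a Veronese embedding, $Y\subset\mathbb P^{n_0-1}$ is defined as a scheme by
quadrics $g_1,\dots,g_r$. Let $Y'\subset\Af^{n_0}$ be the cone they define, so
that $Y'\setminus\{0\}$ is a $\mathbb G_m$-bundle over $Y$. For
$n=c(N-1)\ge n_0$ we regard the $g_i$ as forms in $n$ variables, and apply
Proposition~\ref{cone} with $W=Y'\times\Af^{n-n_0+r}$. The image of $W'$ in
$W$ is an open neighbourhood of $0$. It therefore contains a non-zero point of
the line in $Y'\times\{0\}$ which corresponds to $p$. Near this point, $W$ is
isomorphic to an open subset of $Y\times\Af^{n-n_0+r+1}$.
\end{proof}

\begin{remark}
The representation scheme is smooth over the character scheme at irreducible
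representations. Hence Theorem~\ref{main} holds for $\Hom(\pi_1M,\SL_N)$ as
well. By base change we also get isomorphisms of complex analytic germs.
\end{remark}

\begin{example}\label{fat}
Let $g_1,\dots,g_r$ be all the monomials of degree two. By
Proposition~\ref{cone}, the ring
\[ k[[y_1,\dots,y_n,z_1,\dots,z_r]]/(y_1,\dots,y_n)^2,\qquad r=n(n+1)/2, \]
occurs on $X_2(M)$ for a hyperbolic link with $n$ components, and on
$X_{n+1}(M)$ for a hyperbolic knot. For $n=1$ we obtain a knot whose
$\SL_2$-character scheme has a generically non-reduced curve as a component.
\end{example}

\section{Manifolds with a bounded number of cusps}
In this last section we show that $N$ and $c$ cannot both be kept fixed in
Theorem~\ref{main}. For closed oriented manifolds the underlying restriction
is well known: the character scheme is locally the critical locus of a
function, cf. \cite{AM}. We only need its quadratic part.

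\begin{proposition}\label{bound}
Let $M$ be a compact connected oriented $3$-manifold whose boundary consists
of $c\ge0$ tori, and let $\chi\in X_N(M)$ be irreducible. If
\[ \widehat{\mathcal O}_{X_N(M),\chi}\cong
   k[[y_1,\dots,y_e,t_1,\dots,t_s]]/(y_1,\dots,y_e)^2, \]
then $e\le c(N^2-1)+1$. If $\chi$ has a regular boundary value, then
$e\le c(N-1)+1$.
\end{proposition}

\begin{proof}
The quadratic parts of the equations of the deformation space are the forms
$u\mapsto\xi([u\cup u])$ on $H^1(M)$, where $\xi$ runs through $H^2(M)^*$, cf.
\cite{GM}. By assumption these are exactly the quadratic forms in the linear
map $y:H^1(M)\to k^e$.

By duality $H^2(M)^*=H^1(M,\partial M)=:U$, and the trilinear form
$\Phi(\xi,u,v)=\int_M\langle\xi,[u,v]\rangle$ on $U$ is symmetric. Let
$\bar y$ be the composition $U\to H^1(M)\to k^e$, and let $e'$ be its rank.
The form $\Phi$ factors through $\bar y$ in its last two arguments, hence in
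all three. So the quadratic forms $\Phi(\xi,\cdot,\cdot)$ span a space of
dimension at most $e'$. But they give all quadratic forms on $\bar y(U)$. Thus
$e'(e'+1)/2\le e'$, that is, $e'\le1$.

The image of $U$ in $H^1(M)$ is $H^1_!(M)$, whose codimension is
$\frac12\dim H^1(\partial M)$. This number is at most $c(N^2-1)$, and it is
$c(N-1)$ in the regular case. Since it is at least $e-e'$, we are done.
\end{proof}

By Example~\ref{fat}, the second bound is within one of being sharp. Together
with Theorem~\ref{main}, the proposition gives

\begin{corollary}\label{iff}
Let $\mathcal S$ be a set of pairs $(N,c)$ with $N\ge2$ and $c\ge1$. Consider
the irreducible characters in $X_N(M)$, where $(N,c)\in\mathcal S$ and $M$ is
the exterior of a hyperbolic link in $S^3$ with $c$ components. Every
singularity of finite type over $\overline\Q$ occurs at one of them, up to a
smooth factor, if and only if $\mathcal S$ is infinite.
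\end{corollary}

{\small
\begin{thebibliography}{CCGLS}

\bibitem[AM]{AM} M. Abouzaid, C. Manolescu. A sheaf-theoretic model for
$\SL(2,\mathbb C)$ Floer homology. {\em J. Eur. Math. Soc.} 22 (2020).

\bibitem[CCGLS]{CCGLS} D. Cooper, M. Culler, H. Gillet, D. Long, P. Shalen.
Plane curves associated to character varieties of 3-manifolds. {\em Invent.
Math.} 118 (1994).

\bibitem[CHW]{CHW} G. Corti\~nas, C. Haesemeyer, C. Weibel. $K$-regularity,
$cdh$-fibrant Hochschild homology, and a conjecture of Vorst. {\em J. Amer.
Math. Soc.} 21 (2008).

\bibitem[CPY]{CPY} P. Choi, J. Porti, S. Yoon. Knots with large character
varieties. arXiv:2602.00976.

\bibitem[De]{De} R. Detcherry. Small Seifert 3-manifolds with non-reduced
$\SL_2(\mathbb C)$-character scheme. arXiv:2602.08760.

\bibitem[DGG]{DGG} T. Dimofte, M. Gabella, A. Goncharov. K-decompositions and
3d gauge theories. arXiv:1301.0192.

\bibitem[El]{El} R. Elkik. Solutions d'\'equations \`a coefficients dans un
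anneau hens\'elien. {\em Ann. Sci. \'Ecole Norm. Sup.} 6 (1973).

\bibitem[Ga]{Ga} H. Garland. A finiteness theorem for $K_2$ of a number field.
{\em Ann. of Math.} 94 (1971).

\bibitem[GA]{GA} F. Gonz\'alez-Acu\~na. Homomorphs of knot groups. {\em Ann.
of Math.} 102 (1975).

\bibitem[GM]{GM} W. Goldman, J. Millson. The deformation theory of
representations of fundamental groups of compact K\"ahler manifolds. {\em
Publ. Math. IH\'ES} 67 (1988).

\bibitem[HP]{HP} M. Heusener, J. Porti. The scheme of characters in $\SL_2$.
{\em Trans. Amer. Math. Soc.} 376 (2023).

\bibitem[JL]{JL} D. Johnson, C. Livingston. Peripherally specified homomorphs
of knot groups. {\em Trans. Amer. Math. Soc.} 311 (1989).

\bibitem[Ka]{Ka} A. Kawauchi. Almost identical imitations of
$(3,1)$-dimensional manifold pairs. {\em Osaka J. Math.} 26 (1989).

\bibitem[KM]{KM} M. Kapovich, J. Millson. On representation varieties of
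3-manifold groups. {\em Geom. Topol.} 21 (2017).

\bibitem[LiM]{LiM} L. Liechti, J. March\'e. Overcommuting pairs in groups and
3-manifolds bounding them. arXiv:1903.11418.

\bibitem[LM]{LM} A. Lubotzky, A. Magid. Varieties of representations of
finitely generated groups. {\em Mem. Amer. Math. Soc.} 336 (1985).

\bibitem[Mi]{Mi} J. Milnor. {\em Introduction to algebraic $K$-theory.}
Princeton Univ. Press, 1971.

\bibitem[PP]{PP} D. Panov, A. Petrunin. Telescopic actions. {\em Geom. Funct.
Anal.} 22 (2012).

\bibitem[Ra]{Ra} I. Rapinchuk. On the character varieties of finitely
generated groups. {\em Math. Res. Lett.} 22 (2015).

\bibitem[St]{St} R. Steinberg. {\em Lectures on Chevalley groups.} Yale
University, 1968.

\bibitem[TT]{TT} R. Thomason, T. Trobaugh. Higher algebraic $K$-theory of
schemes and of derived categories. In {\em The Grothendieck Festschrift III},
Birkh\"auser, 1990.

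\bibitem[V]{V} R. Vakil. Murphy's law in algebraic geometry: badly-behaved
deformation spaces. {\em Invent. Math.} 164 (2006).

\bibitem[vdK]{vdK} W. van der Kallen. The $K_2$ of rings with many units. {\em
Ann. Sci. \'Ecole Norm. Sup.} 10 (1977).

\bibitem[W]{W} C. Weibel. {\em The $K$-book.} Amer. Math. Soc., 2013.

\end{thebibliography}}

\end{document}
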